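\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\epsilon}
\newcommand{\ed}{\mathrm{ed}}
\newcommand{\sub}{\mathrm{sub}}
\newcommand{\jump}{\mathrm{jump}}
\newcommand{\loss}{\mathrm{loss}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\Refine}{\emph{Refine}}
\newcommand{\US}{\emph{UpdateState}}
\newcommand{\UC}{\emph{UpdateCell}}

\begin{document}

\title{Approximating Weighted Edit Distance Within Factor $1+\eps$\\ in Almost Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The edit distance of two strings is the least total cost of insertions, deletions and substitutions that align them. For unit costs, Chakraborty, Das, Goldenberg, Kouck\'y and Saks (2018) approximated it within a constant factor in time $\tO(n^{12/7})$, and OpenAI (2026) obtained factor $1+\eps$ in expected time $n^{1+o(1)}$. For metric costs, the best known bounds are factor $3+\eps$ in time $\tO(n^{8/5})$ and factor $3$ in time $\tO(n^{40/21})$.

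We give a randomized algorithm that finds a $(1+\eps)$-approximate alignment in time $n^{1+O(\log\log\log n/\log\log n)}$, for every fixed $\eps>0$. It handles all metric costs, and also arbitrary non-negative substitution costs when insertions and deletions have unit cost.
\end{abstract}

\section{Introduction}
\label{sec:intro}

\noindent{\bf Exact computation.}
An \emph{alignment} of strings $x,y$ is a list of index pairs $(i,j)$, strictly increasing in both coordinates. A pair costs $\sub(x_i,y_j)\ge0$, and an unpaired letter $\mathsf a$ of either string costs its \emph{gap cost} $g(\mathsf a)\ge0$. The \emph{edit distance} $\ed(x,y)$ is the least cost of an alignment. We call the costs \emph{admissible} if
\begin{equation}\label{eq:adm}
|g(\mathsf a)-g(\mathsf b)|\le \sub(\mathsf a,\mathsf b)\qquad\text{for all letters }\mathsf a,\mathsf b.
\end{equation}
Unit costs are admissible. So are \emph{metric costs}, which come from a metric on the alphabet extended by a gap symbol. If $g\equiv1$, every substitution table is admissible.

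Dynamic programming computes $\ed(x,y)$ in quadratic time~\cite{WF74}. Under the Strong Exponential Time Hypothesis the exponent is optimal, even for unit costs~\cite{BI15}. A distance $k$ can be computed in time $O(n+k^2)$ for unit costs~\cite{LV88} and for integer metric costs~\cite{Wan26}.

\smallskip\noindent{\bf Approximation algorithms.}
Consider unit costs first. Andoni, Krauthgamer and Onak~\cite{AKO10} obtained factor $(\log n)^{O(1/\delta)}$ in time $n^{1+\delta}$. Chakraborty, Das, Goldenberg, Kouck\'y and Saks~\cite{CDGKS} obtained a constant factor in time $\tO(n^{12/7})$. This was improved to factor $3+o(1)$ in time $n^{8/5+o(1)}$~\cite{GRS20} and, following~\cite{BR20,KS20}, to a factor depending only on $\delta$ in time $n^{1+\delta}$~\cite{AN20}. Mao and Rubinstein~\cite{MR26} reached factor $1+\eps$ in time $n^2/2^{\log^{\Omega(1)}n}$. The strongest result is due to OpenAI~\cite{Ope26}: for each fixed $\eps$, a $(1+\eps)$-estimate in expected time $n^{1+o(1)}$.

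Much less is known for metric costs. Kuszmaul~\cite{Kus19} gave factor $O(n^\delta)$ in time $\tO(n^{2-\delta})$. Mader, Tavasoli and Wang~\cite{MTW26} and Das, Kipouridis and Kociumaka~\cite{DKK26} extended the method of~\cite{CDGKS} to get factor $3+\eps$ in time $\tO(n^{7/4})$ and $\tO(n^{8/5})$, respectively. Gorbachev~\cite{Gor26} obtained factor $3$ in time $\tO(n^{40/21})$. His revised version also studies approximation schemes, and notes that~\cite{Ope26} does not cover weights. To our knowledge, for general metrics no factor below $3$ was known in truly sub-quadratic time, and no constant factor was known with exponent below $8/5$.

\smallskip\noindent{\bf Our results.}
Throughout, logarithms are binary, $n\ge16$, $L=\lceil\log n\rceil$ and $\ell=\lceil\log L\rceil$.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given $\eps\in(0,1)$, strings $x,y$ of length at most $n$, and oracle access to admissible costs, outputs an alignment in worst-case time
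\[
n^{1+O(\log(\ell/\eps)/\ell)}.
\]
With probability at least $1-n^{-5}$ the alignment costs at most $(1+\eps)\ed(x,y)$.
\end{theorem}

Costs may be arbitrary reals. As in~\cite{DKK26}, a cost query or an arithmetic operation on costs takes unit time. The constant in the exponent is absolute. Hence the time is $n^{1+O(\log\log\log n/\log\log n)}$ for $\eps\ge(\log\log n)^{-O(1)}$, and it is truly sub-quadratic down to $\eps=(\log n)^{-c}$ for some $c>0$. The constants are very large, so the result is of asymptotic interest only.

For metric costs the theorem lowers the factor from $3+\eps$ to $1+\eps$ and the exponent from $8/5$ to $1+o(1)$. It also covers non-metric costs, such as matching with wildcards. Some condition like~\eqref{eq:adm} is necessary, since for unrestricted costs every approximation needs $\Omega(n^2)$ queries~\cite{Gor26}.

For unit costs and fixed $\eps$, time $n^{1+o(1)}$ is already known, and our gain is in the lower-order term. That term is not quantified in the theorem of~\cite{Ope26}. With the parameters chosen there, the bound for the initial estimates alone carries a factor $n^{\Theta((\log\log\log n)^{-1/4})}$. Theorem~\ref{thm:main} also gives a joint bound in $n$ and $\eps$ and an explicit alignment, neither of which is claimed in~\cite{Ope26}.

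We derive Theorem~\ref{thm:main} from a statement that does not mention strings. A \emph{Lipschitz chain} consists of a set $\cZ=\{0,\dots,Z\}$ of \emph{shifts} and integer-valued functions $c_1,\dots,c_n$ on $\cZ^2$, with $Z$ and all values bounded by a fixed polynomial in $n$, such that
\begin{itemize}
\item[(C1)] $c_i(z,z')\ge\max\{1,|z-z'|\}$, and
\item[(C2)] $c_i$ is $1$-Lipschitz in each argument.
\end{itemize}
The cost of a sequence $z_0,\dots,z_n\in\cZ$ is $\sum_i c_i(z_{i-1},z_i)$.

\begin{theorem}\label{thm:chain}
Let $\eps\in(0,1/32]$. Suppose we can query integer-valued functions $\tilde c_i$ with $c_i\le\tilde c_i\le(1+\eps)c_i$, where $c_1,\dots,c_n$ is a Lipschitz chain. Given $z_0,z_n$, one can find in time $n^{1+O(\log(\ell/\eps)/\ell)}$ a sequence from $z_0$ to $z_n$ whose cost, with probability at least $1-n^{-7}$, is at most $1+16\eps$ times the minimum.
\end{theorem}

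\noindent{\bf Origin of the ideas.}
The plan of the algorithm comes from~\cite{Ope26}. From that work we take:
\begin{itemize}
\item the repeated refinement of a lazily evaluated table, and the way its recursive calls are counted;
\item averaged cost proxies, and the narrow band they predict by a telescoping variance bound (which builds on~\cite{MR26});
\item online learning inside the band, together with samples shared among nearby subproblems.
\end{itemize}
Our initial table adapts the tree distance and precision sampling of~\cite{AKO10}, following the treatment in~\cite{Ope26}. Discarding cheap letters goes back to~\cite{Kus19}; see also~\cite{DKK26}.

We add three things. The first is the reduction to Lipschitz chains, along with an algorithm whose time does not depend on the number of shifts in play. The second is a clipping rule under which every value the refinement computes is a certified upper bound. The third is an explicit divide-and-conquer learner for decreasing path costs. It combines optimistic exponential weights~\cite{RS13}, a correction term in the spirit of~\cite{SL14}, and the composition of local learners as in~\cite{ZJBP07}. The proofs below are self-contained, apart from standard tail bounds.

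\smallskip\noindent{\bf The framework of the algorithm.}
Let $M=\lceil L^{1/4}\rceil$. Form a tree of intervals with root $\{1,\dots,n\}$ by splitting every interval $I$ with $|I|>1$ into $\min\{M,|I|\}$ nearly equal consecutive parts. Its depth is at most $D=\lceil\log_Mn\rceil=\Theta(L/\ell)$.

A \emph{state} is a triple $s=(I,z,z')$, where $I$ is a node and $z,z'\in\cZ$. There are $n^{O(1)}$ states. The cost $c(s)=c_I(z,z')$ is the minimum of $\sum_{i\in I}c_i(z_{i-1},z_i)$ over sequences that start at $z$ and end at $z'$. Each $c_I$ inherits (C1) and (C2). A \emph{table} assigns a number to every state.

An \emph{outline} of $s$ is a list $a$ of states $a_i=(I_i,t_i,t_i')$, $1\le i\le k$, whose intervals partition $I$ from left to right. For a table $F$ put
\[
\jump(a)=|z-t_1|+\sum_{i<k}|t_i'-t_{i+1}|+|t_k'-z'|,\qquad F(a)=\jump(a)+\sum_iF(a_i).
\]
By (C2), $c(s)\le c(a)$.

The algorithm has two parts. The first provides an \emph{initial table} $U_0$ with
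\begin{equation}\label{eq:seed}
U_0=\tilde c\ \text{ at leaves},\qquad 4c\le U_0\le A_0c\ \text{ at internal nodes},\qquad A_0=2^{2\ell^2}.
\end{equation}
The second, the \emph{refinement algorithm}, repeatedly reduces the approximation factor. We call $U_0(a)$ the \emph{price} of the outline $a$. A number is \emph{certified} for $s$ if the algorithm holds an outline of $s$ whose price is at most that number. The next facts follow from $U_0\ge c$ and the triangle inequality for jumps.

\begin{proposition}\label{prop:cert}
\begin{enumerate}
\item $U_0(s)$ is certified for $s$, and every number certified for $s$ is at least $c(s)$.
\item If $u$ is certified for $(I,z,z')$, then $u+|z-t|+|z'-t'|$ is certified for $(I,t,t')$.
\item If $a$ is an outline of $s$ and each $F(a_i)$ is certified for $a_i$, then $F(a)$ is certified for $s$.
\end{enumerate}
\end{proposition}

\noindent{\bf Simplifying assumptions.}
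Let $\alpha$ be the largest power of $2$ not exceeding $\eps/\ell^8$, and put
\[
\kappa=\alpha^2,\qquad \theta=\alpha^6,\qquad \eta=\frac{\eps\theta}{12M},\qquad R=\lceil L/\ell^5\rceil,\qquad \Lambda=2^{5\ell^2}.
\]
In proving Theorem~\ref{thm:chain} we assume that $n$ exceeds a large constant and that $\alpha\ge L^{-1/100}$. Otherwise $\log(\ell/\eps)=\Omega(\ell)$, and dynamic programming in time $O(nZ^2)$ meets the claimed bound. We also assume~\eqref{eq:seed} until Section~\ref{sec:seed}.

\smallskip\noindent{\bf Organization of the paper.}
Section~\ref{sec:overview} explains the refinement algorithm informally, and Section~\ref{sec:refine} defines and analyzes it. Section~\ref{sec:seed} constructs the initial table. Section~\ref{sec:sum} proves the two theorems.

\section{Refinement algorithm: Overview}
\label{sec:overview}

We are given a table $U\le Ac$ and want a table within $O(\eps A)c$ of $c$. We define a decreasing sequence of tables $V_0,\dots,V_R$, one per \emph{round}, and evaluate entries only on demand.

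An entry may inspect $2^{O(\ell^2)}$ entries of earlier rounds. This is affordable because there are few rounds. In its own round it may inspect only $(\ell/\eps)^{O(1)}$ entries per child on average, because this factor is paid on every level of the tree.

The obvious update minimizes over all ways of cutting a state into child states, using the previous round's values. It delays information by one round per level, so it needs $D\gg R$ rounds. Our goal is to cut the average delay to $O(\alpha\ell^3)$ rounds per level.

\smallskip\noindent{\bf Locating the optimal sequence: guides.}
We first smooth $U$ into a proxy $W$ that is nearly additive along an optimal sequence. The change of shift per unit of proxy cost then behaves like a bounded martingale down the tree. So at most nodes the shift is nearly a linear function of the proxy cost spent so far.

Two nearly cheapest sequences with this property must be close to each other, unless the slope is close to $\pm1$. In that exceptional case (C1) shows that the proxy is already accurate. Otherwise any one such sequence serves as a \emph{guide}, and the optimal sequence lies in a narrow \emph{band} around it.

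\smallskip\noindent{\bf Small improvements: online learning.}
In each round we choose one sequence in the band, using only earlier rounds, and evaluate it with the current values of the children. If the children's values are nearly constant across the band in every round, then the total regret over all rounds is a small fraction of the cost of the state.

\smallskip\noindent{\bf Large improvements: cells and clipping.}
To make the children's values nearly constant, we group nearby states into \emph{cells}. Each cell $C$ has a coarse value $G_r(C)$, and the parent clips the values of the states in $C$ to a short interval around it. To compute $G_r(C)$, we compare the guides of the states in $C$ on one shared sample and evaluate the winner in full.

Clipping from below can discard an improvement. However, this happens only when the value of a state drops by a factor $1-\kappa$ in one round. Such rounds are few, and in each of them the shared sample limits the loss to an $O(\theta)$ fraction of the cell's scale. Since $\theta\ll\kappa$, the total loss is small.

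\section{Refinement algorithm: pseudo-code and analysis}
\label{sec:refine}

In this section $U$ is a certified table that equals $\tilde c$ at leaves and satisfies $U\le Ac$, where $2\le A\le A_0$.

\subsection{Pseudo-code}

\noindent{\bf Routes.}
For a power of two $h$, possibly less than $1$, let $\Gamma_h=\cZ\cap h\mathbb Z$. These grids are nested, and rounding a shift down to $\Gamma_h$ moves it by less than $h$.

Let $s=(I,z,z')$, where $I$ has children $I_1,\dots,I_k$. Let $h=h(s)$ be the largest power of two not exceeding $U_0(s)/(A_0L^3)$, and put
\[
P(s)=\{t\in\Gamma_h:|t-z|\le2U_0(s)\}.
\]
Then $h\le c(s)/L^3$ and $|P(s)|\le\Lambda$.

A \emph{route} of $s$ is an outline with intervals $I_1,\dots,I_k$ and all shifts in $P(s)$. It is \emph{continuous} if it has the form $a_i=(I_i,t_{i-1},t_i)$, where $t_0,t_k$ are $z,z'$ rounded down to $\Gamma_h$. We then write $t_i(a)$ for $t_i$. All continuous routes of $s$ have the same jump, which is at most $2h$. For a table $F$, let $\cB F(s)$ be the minimum of $F(a)$ over all routes of $s$. At leaves let $\cB F=F$.

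For the analysis, fix an optimal sequence for $s$ and round its shifts at the child boundaries down to $\Gamma_h$. By (C1) they land in $P(s)$. This gives a continuous \emph{reference route} $a^*=a^*(s)$, and by (C2),
\begin{equation}\label{eq:ref}
2h+\sum_ic(a_i^*)\le c(s)+2h(M+1)\le(1+L^{-2})c(s).
\end{equation}

\noindent{\bf Proxies and guides.}
Define
\begin{equation}\label{eq:proxy}
W_0=U,\qquad W_{j+1}=\min\{W_j,\cB W_j\},\qquad W=\frac1R\sum_{j=0}^{R-1}W_j,\qquad w=\cB W.
\end{equation}
These tables are certified, since an average is at least its smallest term. Every route $a$ of $s$ has $W_j(a)\ge W_{j+1}(s)$. Averaging over $j$ gives the first inequality below, and~\eqref{eq:ref} gives the last:
\begin{equation}\label{eq:w}
W(s)-U(s)/R\le w(s)\le W(a^*)\le2Ac(s).
\end{equation}

Fix an internal state $s$ and write $w=w(s)$. Its \emph{slope} is $\lambda=(z'-z)/w\in[-1,1]$, and $s$ is \emph{steep} if $|\lambda|>1-\eps$. For a continuous route let $p_i(a)=\sum_{j\le i}W(a_j)$. The route is \emph{regular} if
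\[
W(a)\le(1+\eta)w\qquad\text{and}\qquad|t_i(a)-t_0(a)-\lambda p_i(a)|\le\eta w\ \text{ for all }i.
\]
The state is \emph{guided} if it is not steep, $w\le2W(s)$, and it has a regular route. Its \emph{guide} $b$ is the lexicographically first regular route. Its \emph{band} consists of the continuous routes $a$ with
\[
|t_i(a)-t_i(b)|\le\rho\ \text{ for all }i,\qquad\text{where }\rho=\frac{3\eta w}{\eps}=\frac{\theta w}{4M}.
\]

\noindent{\bf Cells.}
A \emph{cell} $C$ is given by a node $I$, a power of two $\sigma=\sigma(C)$ called its \emph{scale}, and a \emph{corner} $(u,u')$ whose coordinates are multiples of $\theta\sigma$. It contains the states $(I,t,t')$ with
\[
t,t'\in\Gamma_{\sigma/\Lambda},\qquad t\in[u,u+2\theta\sigma],\qquad t'\in[u',u'+2\theta\sigma].
\]
Cells may overlap. A cell contains at most $\Lambda^2$ states, and any two of them are at $\ell_1$-distance at most $4\theta\sigma$. The \emph{length} of a state or cell is the size of its interval.

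A guided state $s$ with guide $b$ selects a cell $C_i(s)$ at each child $I_i$. The scale $\sigma_i$ of this cell is the least power of two that is at least $W(b_i)+w/M$. Its corner is $(t_{i-1}(b)-\rho,\,t_i(b)-\rho)$, rounded down to multiples of $\theta\sigma_i$. Only cells selected by some state are used.

\begin{lemma}\label{lem:band}
Let $s$ be guided.
\begin{enumerate}
\item $\sum_i\sigma_i\le6w$.
\item Every route $a$ in the band has $a_i\in C_i(s)$ for all $i$.
\item Every regular route $a$ lies in the band and has $W(a_i)\le\sigma_i$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first part, $\sum_i\sigma_i\le2(W(b)+w)\le6w$.

For the second part, the shifts lie in the required ranges because $2\rho\le\theta\sigma_i$. They lie on the required grid because $\sigma_i\le6w\le12A_0U_0(s)\le24A_0^2L^3h\le\Lambda h$.

For the third part, let $0<i<k$ and $\delta=|t_i(a)-t_i(b)|$. The route $(a_1,\dots,a_i,b_{i+1},\dots,b_k)$ has $W$-value $W(b)+p_i(a)-p_i(b)+\delta$, and this is at least $w$. The same holds with $a$ and $b$ exchanged. Hence
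\[
|p_i(a)-p_i(b)|\le\delta+\eta w.
\]
Both routes are regular and $s$ is not steep, so $\delta\le(1-\eps)(\delta+\eta w)+2\eta w$. Therefore $\delta\le\rho$ and $|p_i(a)-p_i(b)|\le2\rho$. The latter bound also holds for $i=0$ and $i=k$. Thus $W(a_i)\le W(b_i)+4\rho\le\sigma_i$.
\end{proof}

\noindent{\bf The online rule.}
The \emph{oscillation} of a function is its maximum minus its minimum.

\begin{lemma}\label{lem:online}
Let $P_0,\dots,P_k$ be nonempty sets of size at most $\Lambda$, with $|P_0|=|P_k|=1$ and $k\le2^q$. For $0\le r\le R$ let $f_{r,i}:P_{i-1}\times P_i\to\mathbb R_{\ge0}$. Suppose that each $f_{r-1,i}-f_{r,i}$ is non-negative and has oscillation at most a given number $o_i>0$. Put $o=\sum_io_i$, and for a path $a=(t_0,\dots,t_k)$ put $f_r(a)=\sum_if_{r,i}(t_{i-1},t_i)$.

There is an explicit rule that produces a distribution $\pi_r$ on paths from $f_0,\dots,f_{r-1}$, such that for every path $a$,
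\[
\sum_{r=1}^R\E_{\pi_r}f_r\le\sum_{r=1}^Rf_r(a)+q\alpha f_0(a)+\frac{q\,o\ln\Lambda}{\alpha}.
\]
\end{lemma}

\begin{proof}
Let $\Delta_r=f_{r-1}-f_r$. We construct, for each $\beta\in[0,1]$, a rule with
\begin{equation}\label{eq:induct}
\sum_r\E_{\pi_r}[f_{r-1}-\beta\Delta_r]\le\sum_r\big(f_{r-1}(a)-\beta(1-\alpha)^q\Delta_r(a)\big)+\frac{q\,o\ln\Lambda}{\alpha}.
\end{equation}
The case $\beta=1$ gives the lemma, since $1-(1-\alpha)^q\le q\alpha$ and $\sum_r\Delta_r(a)\le f_0(a)$.

We use induction on $k$. If $k=1$ there is only one path, and~\eqref{eq:induct} holds because $\Delta_r\ge0$. Otherwise let $j=\lfloor k/2\rfloor$ and $\beta'=(1-\alpha)\beta$. For each $t\in P_j$, fix $t_j=t$ and apply the induction hypothesis to both halves, with parameters $\beta'$ and $q-1$. Let $\pi_r^t$ be the product of the two distributions, and put
\[
H_r(t)=\E_{\pi_r^t}f_{r-1},\qquad X_r(t)=\E_{\pi_r^t}\Delta_r.
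\]
Then $X_r\ge0$, and $X_r$ has oscillation at most $o$. With $\nu=\alpha/o$ define
\[
\omega_r(t)=\exp\Big(-\nu\sum_{r'<r}\big(H_{r'}(t)-\beta'X_{r'}(t)\big)\Big),\qquad\Phi_r=\sum_t\omega_r(t).
\]
To sample from $\pi_r$, draw $t$ with probability proportional to $\omega_r(t)e^{-\nu H_r(t)}$, and then draw a path from $\pi_r^t$. This uses only $f_0,\dots,f_{r-1}$.

With expectations over this choice of $t$, we have $\Phi_{r+1}/\Phi_r=\E e^{\nu\beta'X_r}/\E e^{\nu H_r}$. Jensen's inequality gives $\ln\E e^{\nu H_r}\ge\nu\E H_r$. The variable $y=\nu\beta'(X_r-\min X_r)$ lies in $[0,\alpha]$, where $e^y\le1+(1+\alpha)y$. As $\min X_r\ge0$, it follows that
\[
\ln\E e^{\nu\beta'X_r}\le(1+\alpha)\nu\beta'\,\E X_r\le\nu\beta\,\E X_r.
\]
So $\nu\,\E[H_r-\beta X_r]\le\ln\Phi_r-\ln\Phi_{r+1}$. Let $t^*$ be the $j$-th point of $a$. Sum over $r$, using $\Phi_1\le\Lambda$ and $\Phi_{R+1}\ge\omega_{R+1}(t^*)$:
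\[
\sum_r\E_{\pi_r}[f_{r-1}-\beta\Delta_r]\le\sum_r\big(H_r(t^*)-\beta'X_r(t^*)\big)+\frac{o\ln\Lambda}{\alpha}.
\]
Adding the induction hypotheses for the two halves bounds the sum on the right and gives~\eqref{eq:induct}.
\end{proof}

\noindent{\bf The procedures.}
The following pseudo-code defines random tables. Section~\ref{sec:time} evaluates only the entries that are needed. Every call has its own random coins. At leaves, $V_r=V_0$ and $G_r=G_0$ for all $r$. We abbreviate
\[
V_r^-=\min\{V_{r-1},\cB V_{r-1}\},\qquad Y_r(s)=\sum_iG_r(C_i(s))\quad\text{for guided }s.
\]

\medskip\noindent{\bf Algorithm 1:} \Refine$(U)$
\begin{enumerate}
\item Define $W$ by~\eqref{eq:proxy}. Set $V_0=W$ and $G_0(C)=\min_{s\in C}W(s)$.
\item For $r=1,\dots,R$, visit the internal nodes from the bottom up. At each node, call \US$(s,r)$ for all its states and \UC$(C,r)$ for all its cells.
\item Perform $L^2$ independent runs of step 2. Return the entrywise minimum of their tables $V_R$.
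\end{enumerate}

\noindent{\bf Algorithm 2:} \US$(s,r)$
\begin{enumerate}
\item If $s$ is not guided, set $V_r(s)=V_r^-(s)$ and stop.
\item For routes $a$ in the band and $0\le j\le r$, let $f_{j,i}(a_i)$ be the point closest to $V_j(a_i)$ in the interval
\[
\big[(1-\kappa)G_j(C_i(s)),\ G_j(C_i(s))+4\theta\sigma_i\big].
\]
\item Draw a route $a$ of the band from the distribution $\pi_r$ of Lemma~\ref{lem:online}, with $o_i=4\kappa\sigma_i$ and $q=\ell$.
\item Set $V_r(s)=\min\{V_r^-(s),\ 2h(s)+f_r(a)\}$.
\end{enumerate}

\noindent{\bf Algorithm 3:} \UC$(C,r)$, where $C$ has node $I$ and scale $\sigma$
\begin{enumerate}
\item Set $G_r(C)=\min\{G_{r-1}(C),\ \min_{s\in C}V_r^-(s)\}$.
\item The \emph{candidates} are the guided states $s\in C$ with $\theta\sigma\le w(s)\le2\sigma$. If there are none, stop.
\item Let $\mathcal C$ be the set of cells selected by candidates. Sample each $C'\in\mathcal C$ independently with probability $\gamma(C')=\min\{1,\sigma(C')/(\theta^3\sigma)\}$. If the sampled cells have total length more than $\theta^{-7}|I|$, stop.
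\item For each candidate $s$, let $\widehat Y(s)$ be the sum of $G_r(C')/\gamma(C')$ over the sampled cells $C'$ selected by $s$. Let $\hat s$ minimize $\widehat Y$.
\item Replace $G_r(C)$ by $\min\{G_r(C),\ Y_r(\hat s)+50\theta\sigma\}$.
\end{enumerate}

\begin{proposition}\label{prop:basic}
For every outcome of the coins:
\begin{enumerate}
\item $V_r(s)$ is certified for $s$, and $G_r(C)$ is certified for some state of $C$.
\item $V_r$ and $G_r$ are non-increasing in $r$, and $G_r(C)\le\sigma(C)$. For $r\ge1$, $V_r\le V_r^-\le w$.
\item The functions $f_{r,i}$ of a guided state satisfy the hypotheses of Lemma~\ref{lem:online}.
\end{enumerate}
\end{proposition}

\begin{proof}
The first part is an induction using Proposition~\ref{prop:cert}. The number $G_r(C_i(s))+4\theta\sigma_i$ is certified for every state of $C_i(s)$. By Lemma~\ref{lem:band}, this includes $a_i$ for each route $a$ in the band. The value $f_{r,i}(a_i)$ is at least the smaller of this number and $V_r(a_i)$, so it is certified. Hence $V_r(s)$ is certified. Following the guide of $\hat s$ certifies $2h(\hat s)+Y_r(\hat s)+24\theta w(\hat s)$ for $\hat s$. This is at most $Y_r(\hat s)+50\theta\sigma$, because $2h(\hat s)\le\theta w(\hat s)$ and $w(\hat s)\le2\sigma$.

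Monotonicity is built into the updates. Also $G_0(C_i(s))\le W(b_i)\le\sigma_i$ and $V_1^-\le\cB W=w$.

Finally, $f_{r,i}(a_i)$ is the median of three non-negative quantities that are non-increasing in $r$. Each $f_{r,i}$ has oscillation at most $(\kappa+4\theta)\sigma_i\le2\kappa\sigma_i$. So a difference of two of them has oscillation at most $o_i$.
\end{proof}

\noindent{\bf Successful sampling.}
A call \UC$(C,r)$ that has candidates is \emph{successful} if it does not stop in step 3 and $|\widehat Y(s)-Y_r(s)|\le\theta\sigma$ for all candidates $s$. After a successful call,
\begin{equation}\label{eq:success}
G_r(C)\le Y_r(s)+52\theta\sigma\qquad\text{for every candidate }s.
\end{equation}

\begin{proposition}\label{prop:sample}
For any fixed values of the tables at the children, a call that has candidates is successful with probability at least $1-\theta$.
\end{proposition}

\begin{proof}
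For a fixed candidate, $\widehat Y(s)$ is a sum of independent terms with mean $Y_r(s)\le6w(s)\le12\sigma$. Each term that is not constant lies in $[0,\theta^3\sigma]$, so the variance is at most $12\theta^3\sigma^2$. By Bernstein's inequality, the error exceeds $\theta\sigma$ with probability at most $2e^{-1/(25\theta)}$. Since $1/\theta\ge\ell^{48}$, a union bound over at most $\Lambda^2$ candidates gives failure probability at most $\theta/2$.

Next we count the cells of $\mathcal C$ at a fixed child $I_i$. Their scales lie in $[\theta\sigma/M,12\sigma]$, so there are $O(\ell)$ different scales. Consider a candidate with guide $b$ that selects a cell of scale $\sigma'$ at $I_i$. By (C1),
\[
|t_{i-1}(b)-t_0(b)|\le W(b)\le4\sigma\qquad\text{and}\qquad|t_i(b)-t_{i-1}(b)|\le W(b_i)\le\sigma'.
\]
Moreover, $t_0(b)$ is within $\sigma$ of the first corner coordinate of $C$. So the first corner coordinate of the selected cell has $O(\sigma/(\theta\sigma'))$ possible values. Given the first, the second has $O(1/\theta)$ possible values.

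Each of these cells is sampled with probability at most $\sigma'/(\theta^3\sigma)$. Thus $O(\ell\theta^{-5})$ cells are sampled per child in expectation, and their expected total length is $O(\ell\theta^{-5})|I|$. By Markov's inequality, step 3 stops with probability $O(\ell\theta^2)\le\theta/2$.
\end{proof}

\subsection{Properties of the refinement algorithm}

\begin{theorem}\label{thm:refine}
The table $U'$ returned by \Refine$(U)$ is certified and equals $\tilde c$ at leaves. With probability $1-n^{-\omega(1)}$, it satisfies $U'\le(1+8\eps A)c$ at all states.
\end{theorem}

\begin{proof}
The first assertion follows from Proposition~\ref{prop:basic}. Fix an internal state $s_0$ and let $c_0=c(s_0)$. We show that a single run satisfies
\begin{equation}\label{eq:goal}
\E V_R(s_0)\le(1+4\eps A)c_0.
\end{equation}
Since $V_R(s_0)\ge c_0$, Markov's inequality then gives $V_R(s_0)\le(1+8\eps A)c_0$ with probability at least $1/2$. The $L^2$ runs and a union bound over states finish the proof.

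The \emph{reference tree} has root $s_0$, and the children of an internal state $s$ are the states of $a^*(s)$. This tree does not depend on the coins of \Refine. Let $\cT$ be the set of its internal states. Suppose we prune the tree by removing all descendants of some states. By~\eqref{eq:ref} and induction on the height, the pruned tree satisfies
\begin{equation}\label{eq:cut}
\sum_{s\text{ internal}}2h(s)+\sum_{s\text{ terminal}}c(s)\le(1+L^{-2})^Dc_0\le(1+\eps)c_0.
\end{equation}
Pruning at each depth in turn gives $\sum_{s\in\cT}c(s)\le2Dc_0$.

Call $s\in\cT$ \emph{good} if it is guided and $a^*(s)$ is regular. Call it \emph{bad} if it is neither good nor steep.

\begin{claim}\label{claim:bad}
$\sum_{s\text{ bad}}W(a^*(s))=O\big(ADc_0/(R\eta^2)\big)$.
\end{claim}

\begin{proof}
For $s\in\cT$ define
\[
d(s)=W(a^*)-w(s),\qquad e(s)=w(s)-W(s)+U(s)/R.
\]
Both are non-negative by~\eqref{eq:w}. The sum of $W(a^*)-W(s)$ over $\cT$ telescopes. It is at most $\sum_{\cT}2h$ plus the sum of $\tilde c$ over the leaves, which is at most $4c_0$ by~\eqref{eq:cut}. As $R\le D$,
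\begin{equation}\label{eq:defect}
\sum_{s\in\cT}(d(s)+e(s))\le4c_0+2ADc_0/R=O(ADc_0/R).
\end{equation}

For a state $s=(I,z,z')$ let $\zeta(s)=z'-z$ and $\psi(s)=\zeta(s)^2/W(s)$. By (C1), $0\le\psi\le c$. For $s\in\cT$ with slope $\lambda$ put
\[
v(s)=\sum_i\frac{\big(\zeta(a_i^*)-\lambda W(a_i^*)\big)^2}{W(a_i^*)}
=\sum_i\psi(a_i^*)-2\lambda\sum_i\zeta(a_i^*)+\lambda^2\sum_iW(a_i^*).
\]
We have $|\sum_i\zeta(a_i^*)-\zeta(s)|\le h(s)$ and $\sum_iW(a_i^*)\le w(s)+d(s)$. Since $\lambda=\zeta(s)/w(s)$ and $|\lambda|\le1$,
\[
v(s)\le\sum_i\psi(a_i^*)-\frac{\zeta(s)^2}{w(s)}+2h(s)+d(s).
\]
Furthermore,
\[
\psi(s)-\frac{\zeta(s)^2}{w(s)}=\frac{\zeta(s)^2}{w(s)W(s)}\big(w(s)-W(s)\big)\le e(s).
\]
Hence $v(s)\le\sum_i\psi(a_i^*)-\psi(s)+2h(s)+d(s)+e(s)$. The $\psi$-terms telescope, so~\eqref{eq:cut} and~\eqref{eq:defect} give $\sum_{\cT}v=O(ADc_0/R)$.

Suppose that $s$ is not steep and that $d(s)+e(s)+v(s)\le\eta^2w(s)/2$. Then $w(s)\le2W(s)$ and $W(a^*)\le(1+\eta)w(s)$. By Cauchy--Schwarz,
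\[
\sum_i|\zeta(a_i^*)-\lambda W(a_i^*)|\le\sqrt{W(a^*)\,v(s)}\le\eta w(s).
\]
So $a^*$ is regular and $s$ is good. Every bad state therefore has
\[
W(a^*)=w(s)+d(s)\le3\eta^{-2}\big(d(s)+e(s)+v(s)\big).
\]
Summing over the bad states proves the claim.
\end{proof}

The next claim bounds what is lost by clipping from below.

\begin{claim}\label{claim:clip}
Let $C$ be a cell of scale $\sigma$, and let $s\in C$ satisfy $W(s)\le\sigma$. Put
\[
\loss_r=\max\{0,\ (1-\kappa)G_r(C)-V_r(s)\}.
\]
Then $\E\sum_{r=1}^R\loss_r\le16\alpha\sigma$.
\end{claim}

\begin{proof}
At a leaf $G_r(C)\le V_r(s)$, and there is no loss. Otherwise, condition on all coins except those of the calls \UC$(C,\cdot)$. This fixes all tables at the children. It also fixes all $V_r(s)$ and $V_r^-(s)$, because they do not depend on cells of their own node.

Call round $r$ a \emph{drop} if $V_r(s)<(1-\kappa)V_r^-(s)$. Since $G_r(C)\le V_r^-(s)$, only drops have positive loss. If $r$ is the $j$-th drop, then
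\begin{equation}\label{eq:drop}
\loss_r\le V_{r-1}(s)\le(1-\kappa)^{j-1}\sigma.
\end{equation}

We claim that a drop also has $\E\,\loss_r\le53\theta\sigma$. In a drop, $s$ is guided and $V_r(s)$ comes from the drawn route, so $V_r(s)\ge(1-\kappa)Y_r(s)$. If $w(s)<\theta\sigma$, then $\loss_r\le V_r^-(s)\le w(s)<\theta\sigma$. Otherwise $s$ is a candidate, because $w(s)\le2W(s)\le2\sigma$. A successful call then gives $\loss_r\le52\theta\sigma$ by~\eqref{eq:success}. An unsuccessful call has probability at most $\theta$ and gives $\loss_r\le\sigma$.

Take the geometric mean of this bound and~\eqref{eq:drop}, and sum over the drops:
\[
\E\sum_r\loss_r\le8\sqrt\theta\,\sigma\sum_{j\ge1}(1-\kappa)^{(j-1)/2}\le\frac{16\sqrt\theta\,\sigma}{\kappa}=16\alpha\sigma.\qedhere
\]
\end{proof}

Now let $\mathcal V(s)=\E\sum_{r=1}^RV_r(s)$. We bound it for each kind of state in the reference tree.

\smallskip\noindent{\bf Case 1: $s$ is a leaf or steep.}
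At a leaf, $V_r(s)=\tilde c(s)$. At a steep state, $V_r(s)\le w(s)\le|\zeta(s)|/(1-\eps)$. In both cases $\mathcal V(s)\le R(1+2\eps)c(s)$.

\smallskip\noindent{\bf Case 2: $s$ is bad.}
Summing $V_r(s)\le V_{r-1}(a^*)$ over $r$ gives
\[
\mathcal V(s)\le2h(s)R+\sum_i\mathcal V(a_i^*)+W(a^*).
\]

\noindent{\bf Case 3: $s$ is good.}
By Lemma~\ref{lem:band}, $a^*$ lies in the band, $a_i^*\in C_i(s)$, and $W(a_i^*)\le\sigma_i$. Condition on all coins at proper descendants of the node of $s$. This fixes the functions $f_{r,i}$, and the route drawn in round $r$ has distribution $\pi_r$.

Apply Lemma~\ref{lem:online} with $f_0(a^*)\le12w(s)$, $o\le24\alpha^2w(s)$ and $\ln\Lambda=O(\ell^2)$. It shows that the conditional expectation of $\sum_rV_r(s)$ is at most
\[
2h(s)R+\sum_rf_r(a^*)+O(\alpha\ell^3)w(s).
\]
The value $f_{r,i}(a_i^*)$ exceeds $V_r(a_i^*)$ by at most the loss of $a_i^*$ in $C_i(s)$. Remove the conditioning and apply Claim~\ref{claim:clip} to each child. Since $\sum_i\sigma_i\le6w(s)$, we get
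\[
\mathcal V(s)\le2h(s)R+\sum_i\mathcal V(a_i^*)+O(\alpha\ell^3)w(s).
\]

Prune the reference tree at its steep states and add up these inequalities. By~\eqref{eq:w}, $\sum_{\cT}w\le4ADc_0$. Together with~\eqref{eq:cut}, Claim~\ref{claim:bad} and the monotonicity of $V_r$, this gives
\[
\E V_R(s_0)\le\frac{\mathcal V(s_0)}R\le(1+2\eps)(1+\eps)c_0+O\Big(\frac{\alpha\ell^3D}{R}+\frac{D}{R^2\eta^2}\Big)Ac_0.
\]
The first fraction is $O(\alpha\ell^7)=O(\eps/\ell)$. Since $\eta^{-2}=O(M^2\alpha^{-14})=O(L^{0.64})$, the second is $O(\ell^9L^{-0.36})$, whereas $\eps\ge L^{-0.01}$. For large $n$ the right side is therefore at most $(1+4\eps+2\eps A)c_0$. As $A\ge2$, this proves~\eqref{eq:goal}.
\end{proof}

\subsection{Time complexity of the refinement algorithm}
\label{sec:time}

\begin{theorem}\label{thm:time}
Suppose an entry of $U_0$ at node $I$ can be evaluated in time $|I|\,n^{O(1/\ell)}$. Let $U^*$ be obtained from $U_0$ by $2\ell^2$ successive applications of \Refine. Then an entry of $U^*$ at node $I$, together with a certifying outline, can be computed in time $|I|\,n^{O(\log(\ell/\eps)/\ell)}$.
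\end{theorem}

\begin{proof}
Evaluate entries recursively on demand, and store each result in a dictionary. An entry tosses its coins when it is first evaluated, so the values have the distribution defined by the pseudo-code. An outline is stored either as one state or as at most $M$ pointers to outlines at the children.

Give $U_0$ rank $0$, and rank the other tables in the order of their definition. The tables $V_r$ and $G_r$ of all runs of one application share a rank. There are $O(\ell^2R)=O(L/\ell^3)$ ranks. An entry of positive rank at node $I$ needs three things.
\begin{itemize}
\item It reads at most $Q_1=\Lambda^{O(1)}$ entries of lower rank, at $I$ or its children. These determine $P(s)$, the guide and $V_r^-(s)$ for all states $s$ concerned, as well as the distribution $\pi_r$.
\item It reads entries of the same rank only at children of $I$. Their total length is at most $Q_2|I|$, where $Q_2=\theta^{-7}+2$. Indeed, \US{} reads one state and one cell per child, while \UC{} reads its sample and one more cell per child.
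\item It does local work in time $\Lambda^{O(M)}\le n^{1/\ell}$. This is enough to enumerate all routes.
\end{itemize}
All table values are rationals of $L^{O(1)}$ bits. The exponentials in $\pi_r$ are computed to $L^{O(1)}$ bits, so that each draw has total variation error at most $L^{-2}$. Since $f_r\le12w(s)$, this adds at most $12w(s)R/L^2\le\alpha w(s)$ in Case 3 above, which does not affect that bound.

Let $T(j,p)$ be the maximum time per unit of length for an entry of height at most $j$ and rank at most $p$, with $T(-1,p)=0$. For some $T_0=n^{O(1/\ell)}$ we have $T(j,0)\le T_0$ and
\[
T(j,p)\le T_0+Q_1T(j,p-1)+Q_2T(j-1,p).
\]
By induction, $T(j,p)\le T_0(3Q_1)^p(3Q_2)^j$. Finally, $(3Q_1)^p=2^{O(\ell^2\cdot L/\ell^3)}=n^{O(1/\ell)}$ and $(3Q_2)^D=(\ell/\eps)^{O(L/\ell)}$.
\end{proof}

\section{Initial Estimates in Lipschitz Chains}
\label{sec:seed}

A short interval of a chain can have a very large cost, so we cannot afford one array entry per relevant shift. Instead, each node keeps a net of shifts whose spacing follows its sampled precision.

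\begin{lemma}\label{lem:seed}
After $\tO(n)$ randomized preprocessing, the following holds with probability $1-n^{-\omega(1)}$. There is a table $U_0$ satisfying~\eqref{eq:seed}, and any of its entries at node $I$ can be evaluated in time $|I|\,n^{O(1/\ell)}$.
\end{lemma}

\begin{proof}
Fix an internal state $(I,z,z')$. Split $I$ recursively as before, but with branching $B=2^{\ell^2}$. This auxiliary tree has depth at most $D'=O(L/\ell^2)$. Let $K$ range over the powers of two from $1$ to twice the polynomial bound on all costs, and put $\cZ_K=\{t\in\cZ:|t-z|\le K\}$.

\smallskip\noindent{\bf The tree distance.}
For $t\in\cZ_K$ let $T_v(t)=c_i(t,t)$ if $v=\{i\}$ is a leaf. Otherwise let $T_v(t)=\sum_uS_u(t)$, summed over the children $u$ of $v$. In both cases let
\[
S_v(t)=\min_{t'\in\cZ_K}\big(T_v(t')+2|t-t'|\big).
\]
Then $S_v$ is $2$-Lipschitz and $T_v$ is $2B$-Lipschitz. By (C2) and induction, $S_v(t)\ge c_v(t,t)$.

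Suppose $K\ge c_I(z,z)$, and take an optimal sequence for $(I,z,z)$. Let $t_v$ be its shift at the left end of $v$, and let $C_v$ be its cost inside $v$. By (C1), $t_v\in\cZ_K$, and $|t_u-t_v|\le C_v$ for each child $u$ of $v$. Thus $T_v(t_v)\le\sum_uT_u(t_u)+2BC_v$. At a leaf, (C1) and (C2) give $T_v(t_v)\le2C_v$. Hence
\begin{equation}\label{eq:tree}
S_I(z)\le(2+2BD')\,c_I(z,z).
\end{equation}

\noindent{\bf The estimator.}
Give the root the allowance $\mu_I=K$. At an internal node $v$ put $\tau_v=\mu_v/L^3$. Each child $u$ independently draws $\xi_u$ uniformly from $\{1/B,2/B,\dots,1\}$ and receives the allowance $\mu_u=\xi_u\tau_v/L$. Define
\[
\phi_u(y)=\tau_v\cdot\big|\{j\in\mathbb Z_{\ge0}:(j+\xi_u)\tau_v\le y\}\big|.
\]
Choose a net $N_v\subseteq\cZ_K$ of $O(BK/\mu_v)$ points such that each point of $\cZ_K$ is within $\mu_v/(32B)$ of it. For $t\in N_v$, let $\widehat T_v(t)=\tilde c_i(t,t)$ at a leaf, and $\widehat T_v(t)=\sum_u\phi_u(\widehat S_u(t))$ otherwise. For $t\in\cZ_K$ let
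\[
\widehat S_v(t)=\min_{t'\in N_v}\big(\widehat T_v(t')+2|t-t'|\big).
\]

\noindent{\bf Accuracy.}
Let $F_j=2(1+3/L)^j$, so that $F_j\le4$ for $j\le D'$. We show that, with probability $1-n^{-\omega(1)}$, every node $v$ of height $j$ satisfies
\begin{equation}\label{eq:acc}
S_v/F_j-\mu_v\le\widehat S_v\le F_jS_v+\mu_v.
\end{equation}

First condition on $\tau_v$, and fix numbers $y_u\ge0$ with sum $y$. Then $\sum_u\phi_u(y_u)/\tau_v$ is a sum of independent $0/1$ variables, some of them constant. Its mean lies in $[y/\tau_v-1,\,y/\tau_v]$. By Bernstein's inequality,
\begin{equation}\label{eq:conc}
\Big|\sum_u\phi_u(y_u)-y\Big|\le y/L+\mu_v/2
\end{equation}
except with probability $2e^{-L^2/12}$. Apply this to the two lists
\[
y_u^-=\frac{S_u(t)}{F_{j-1}(1+1/L)},\qquad y_u^+=\frac{F_{j-1}S_u(t)}{1-1/L},
\]
which do not depend on any draw. Take a union bound over the $n^{O(1)}$ choices of $I,z,K,v,t$.

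Now assume~\eqref{eq:acc} at the children of $v$. The allowance $\mu_u$ is at most a $1/L$ fraction of each threshold in the definition of $\phi_u$. Comparing threshold by threshold gives
\[
\phi_u(y_u^-)\le\phi_u(\widehat S_u(t))\le\phi_u(y_u^+).
\]
So~\eqref{eq:conc} yields $T_v/F_j-\mu_v/2\le\widehat T_v\le F_jT_v+\mu_v/2$ on $N_v$. These inequalities also hold at leaves. The lower bound in~\eqref{eq:acc} follows at once. For the upper bound, move the minimizer $t'$ in the definition of $S_v(t)$ to the net. This increases $T_v(t')+2|t-t'|$ by at most $\mu_v/8$, and $F_j\mu_v/8\le\mu_v/2$.

Let $E=\min_K4(\widehat S_I(z)+K)$ and $U_0(I,z,z')=\lceil4(E+|z-z'|)\rceil$. By~\eqref{eq:acc}, $E\ge c_I(z,z)$, so $U_0\ge4c$ by (C2). The choice $c_I(z,z)\le K<2c_I(z,z)$ and~\eqref{eq:tree} give $E=O(BD')\,c_I(z,z)$. Since $c_I(z,z)\le2c_I(z,z')$ and $|z-z'|\le c_I(z,z')$, we get $U_0=O(BD')c\le A_0c$.

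\smallskip\noindent{\bf Running time.}
With prefix and suffix minima over $N_v$, one value of $\widehat S_v$ costs a binary search. So one guess $K$ takes time $B^2L^{O(1)}\Xi$, where $\Xi=\sum_vK/\mu_v$ depends only on the draws. As $\E[1/\xi_u]\le1+\ln B\le L$,
\[
\E\,\Xi\le2|I|L^{5D'}=|I|\,n^{O(1/\ell)}.
\]
During preprocessing, make $L^2$ independent sets of draws for each $I$ and keep the one with the smallest $\Xi$. Use it for all $z,z',K$. With probability at least $1-2^{-L^2}$, its $\Xi$ is at most twice the expectation. The union bound above can be taken over all $L^2$ sets, so this selection does not affect accuracy.
\end{proof}

\section{Summing up and returning to strings}
\label{sec:sum}

\begin{proof}[Proof of Theorem~\ref{thm:chain}]
Start from Lemma~\ref{lem:seed} and apply \Refine{} $2\ell^2$ times. For $A\ge4$ we have $1+8\eps A\le A/2$. So Theorem~\ref{thm:refine} applies with $A=A_0,A_0/2,\dots,2$, and the final table satisfies $U^*\le(1+16\eps)c$ with probability $1-n^{-\omega(1)}$.

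It remains to extract a sequence. Let $a$ be the outline that certifies $U^*(s)$. Since $c(a)\ge c(s)$, the bounds~\eqref{eq:seed} give
\[
3\sum_{a_i\text{ internal}}c(a_i)\le U_0(a)-c(a)\le16\eps\,c(s)\le c(s).
\]
Begin with the outline of the root state. Repeatedly replace every internal member $s$ by the outline that certifies $U^*(s)$. The price does not increase, because $U^*(s)\le U_0(s)$. The total cost of the internal members shrinks by a factor of at least $3$ each time. All costs are at least $1$, so after $O(L)$ repetitions only leaves remain.

Each repetition evaluates $U^*$ on disjoint intervals, so Theorem~\ref{thm:time} gives the claimed time. For $0<i<n$ let $z_i$ be the final shift of the $i$-th leaf. By (C2), the sequence $z_0,\dots,z_n$ costs at most the price. If the time bound is ever exceeded, we stop and output an arbitrary sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:chain}]
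If $\eps<1/L$, the quadratic algorithm meets the bound. It suffices to obtain factor $1+O(\eps)$ for $\eps\le1/32$. By exchanging the strings and transposing $\sub$, assume $|x|\ge|y|=m$. Pad $x$ to length $n$ with a letter $\mathsf o$ that has $g(\mathsf o)=0$ and $\sub(\mathsf o,\mathsf b)=g(\mathsf b)$. This does not change the distance.

\smallskip\noindent{\bf The chain.}
First suppose that all costs are integers bounded by a fixed polynomial in $n$, and multiply them by $n$. Let $X_i=\sum_{i'\le i}g(x_{i'})$ and $Y_j=\sum_{j'\le j}g(y_{j'})$. For integers $t,t'$ define
\[
e_i(t,t')=\min\Big\{g(x_i)+|t-t'|,\ \ \min_{1\le j\le m}\big(|t-Y_{j-1}|+\sub(x_i,y_j)+|t'-Y_j|\big)\Big\}.
\]
This function is $1$-Lipschitz in each argument. By~\eqref{eq:adm}, it is at least $|t'-t-g(x_i)|$. Represent position $t$ after $i$ letters by the shift $t-X_i+X_n$, and let $Z=X_n+Y_m$. In these coordinates, the functions $c_i=1+e_i$ form a Lipschitz chain. We seek a sequence from position $t_0=0$ to position $t_n=Y_m$.

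An alignment cuts $y$ into $n$ consecutive pieces, where the $i$-th piece contains the partner of $x_i$ if there is one. Taking the positions $Y_j$ of these cuts as the $t_i$ makes $\sum_ie_i(t_{i-1},t_i)$ at most the cost of the alignment.

\smallskip\noindent{\bf From a sequence to an alignment.}
Conversely, take any sequence and choose one option in each minimum $e_i$. These choices describe a walk on the line from $0$ to $Y_m$. The walk makes free moves at unit price per unit of distance. For each $i$ it either deletes $x_i$, or pairs $x_i$ with some $y_j$ while crossing from $Y_{j-1}$ to $Y_j$. Let $u^+$ and $u^-$ be the total lengths of the upward and downward free moves.

Keep a pair $(i,j)$ if $j$ is larger than in all earlier pairs, and discard it otherwise. The kept pairs form an alignment. Let $J$ be the sum of $g(y_j)$ over the discarded pairs. Consider how far the walk is below its running maximum. This distance is non-negative, grows only in downward moves, and falls by $g(y_j)$ at a discarded pair. Hence $J\le u^-$.

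By~\eqref{eq:adm}, deleting the letters $x_i$ of the discarded pairs costs at most $J$ more than their substitutions. By counting the displacement of the walk, the unpaired letters of $y$ have total gap cost $u^+-u^-+J$. Together these amount to $u^+-u^-+2J\le u^++u^-$. So the alignment costs no more than the chosen options.

\smallskip\noindent{\bf The oracle.}
Let $S=g(x_i)+|t-t'|$. If $S=0$ then $e_i(t,t')=0$, so assume $S>0$. An option $j$ with $|t-Y_{j-1}|>S$ is worse than deletion. By~\eqref{eq:adm}, every option $j$ costs at least $S-2g(y_j)$. Ignoring the letters with $g(y_j)\le\eps S/4$ therefore loses a factor of at most $1+\eps$.

For each remaining letter, $[Y_{j-1},Y_j)$ contains a point $t+q\eps S/4$, where $q$ is an integer with $|q|\le4/\eps+1$. So $O(1/\eps)$ binary searches find all these letters. This gives an option of value $\tilde e_i\le(1+\eps)e_i$, and we set $\tilde c_i=1+\tilde e_i$.

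Apply Theorem~\ref{thm:chain}, and convert its sequence to an alignment using the oracle's options. Write $\ed=\ed(x,y)$ in the units before scaling. The optimum of the chain is at most $n\cdot\ed+n$. So in these units the alignment costs at most
\[
(1+\eps)\big((1+16\eps)\,\ed+16\eps\big).
\]
If $\ed=0$, this is less than $1$, and the cost is $0$. Otherwise it is $(1+O(\eps))\ed$. After rescaling $\eps$, this proves the theorem for polynomially bounded integer costs.

\smallskip\noindent{\bf Arbitrary real costs.}
For $\Delta>0$ let $u=\eps\Delta/(72n^2)$. A \emph{trial with $\Delta$} replaces each cost $p$ by $\lceil\min\{p,\Delta\}/u\rceil$ and runs the integer algorithm. The replacement is computed on demand by binary search. It is monotone and subadditive in $p$, so it preserves~\eqref{eq:adm}.

The trial \emph{passes} if its alignment has true cost less than $\Delta$. Suppose $\ed\le\Delta/4$. Then $u$ times the rounded cost of the output is at most $(1+\eps)(\ed+2nu)<\Delta$. So the output uses no truncated cost, its true cost is at most $(1+\eps)(\ed+2nu)$, and the trial passes.

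Let $g_1<\dots<g_k$ be the positive gap costs that occur in $x$ and $y$. Treat $g_0=0$ as failing and $g_{k+1}=\infty$ as passing. Binary search finds an index $j$ such that $g_j$ fails and $g_{j+1}$ passes. Then $g_j/4\le\ed<g_{j+1}$.

Call a letter \emph{heavy} if its gap cost exceeds $g_j$. Let $\mathcal A$ be the alignment that pairs the heavy letters of $x$ and $y$ in order and pairs nothing else. Give it infinite cost if their numbers differ. If $g_{j+1}>\ed+g_j$, then by~\eqref{eq:adm} an optimal alignment pairs every heavy letter with a heavy letter. In that case $\mathcal A$ costs at most $\ed+2ng_j\le9n\cdot\ed$. Otherwise $g_{j+1}\le5\,\ed$.

Thus $E=\min\{g_{j+1},\mathrm{cost}(\mathcal A)\}$ satisfies $\ed\le E\le9n\cdot\ed$. If $E=0$, output $\mathcal A$. Otherwise a final trial with $\Delta=4E$ has $2nu\le\eps\cdot\ed$, and it returns an alignment of cost at most $(1+\eps)^2\ed$. There are $O(\log n)$ trials, and each errs with probability at most $n^{-7}$.
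\end{proof}

\end{document}
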